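\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref,enumitem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
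\newcommand{\bS}{\mathbf{S}}
\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
\newcommand{\DL}{\mathbf{D}_\Lambda}
\newcommand{\opp}{\mathrm{op}}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\HH}{\mathsf{HH}}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
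\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{arenumerate}{\begin{enumerate}[label={\textup{(\arabic*)}}]}{\end{enumerate}}

\title[Compact type degenerations of surfaces]{Compact type degenerations of surfaces\\[1ex] and smooth families of derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which degenerations of complex projective surfaces can be filled in by smooth and proper triangulated categories.
We say that a semistable degeneration is {\sf of compact type} if its dual complex is acyclic
and the restriction from the Picard scheme of the components to that of the double curves is a split surjection.
We prove that this holds if and only if the generic fiber has a {\sf smooth categorical model} after a base change.
The model can be chosen so that its generic fiber is a gluing of the derived category of the surface
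with derived categories of constant curves and points.

Triple points are allowed, and the dual complex need not be collapsible.
In particular, every degeneration of surfaces with~$p_g = 0$ and~$\rH_1(X,\ZZ) = 0$ has such a model after a base change.
\end{abstract}

\maketitle

\section{Introduction}

Let~$R$ be the local ring of a smooth complex curve at a closed point, with uniformizer~$t$ and fraction field~$K$.
Let~$\cX$ be a regular scheme, flat and projective over~$R$, with generic fiber~$X_K$ and central fiber~$X_0$.
If~$X_0$ is singular, the category~$\Db(\cX)$ is proper but not smooth over~$R$.
A {\sf smooth categorical model} of~$X_K$ is a category~$\cD$, smooth and proper over~$R$, together with an $R$-linear functor
\begin{equation*}
\Db(\cX) \to \cD
\end{equation*}
that is fully faithful over~$K$.
Thus~$\Db(X_K)$ is a semiorthogonal component of~$\cD_K$.
The choice of~$\cX$ plays no role, since any two choices are dominated by a third.
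If~$\cD$ is itself an $R$-linear component of the derived category of a regular projective $R$-scheme,
every embedding of~$\Db(X_K)$ into~$\cD_K$ comes from such a functor, because its kernel extends over~$R$.

Alexeev and Kuznetsov~\cite{AK} discovered that a curve can have a smooth categorical model
although no base change gives it good reduction.
They treated a curve degenerating to two components that meet at one node, the first case of compact type.
In this paper we find all degenerations of \emph{surfaces} that have a smooth categorical model after a base change.

\subsection{Compact type degenerations of surfaces}

By semistable reduction we may assume that~$X_0$ is a reduced simple normal crossing surface.
Let~$X^{(0)}$, $X^{(1)}$, $X^{(2)}$ be the disjoint unions of its components, double curves and triple points,
and let~$\Delta$ be the dual complex. We call~$X_0$ {\sf of compact type} if
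\begin{itemize}
\item
$\Delta$ has the integral homology of a point, and
\item
the difference of restrictions~$\Pic(X^{(0)}) \to \Pic(X^{(1)})$ is a split surjection of group schemes.
\end{itemize}
For a nodal curve the second condition is empty, and the first says that the dual graph is a tree.

Our main result, Theorem~\ref{thm:main}, is that
\emph{$X_K$ has a smooth categorical model after some base change if and only if~$X_0$ is of compact type}.
In this case a base change of degree~$2$ suffices, and over the resulting field~$K'$ the model can be chosen so that
\begin{equation}
\label{eq:intro}
\cD_{K'} = \langle \Db(X_{K'}), \Db(B_{1,K'}), \dots, \Db(B_{m,K'}) \rangle,
\end{equation}
where each~$B_i$ is a point or a double curve of~$X_0$.
As in~\cite{AK}, the extra components come from the construction, and we do not address whether they can be omitted.

This is a criterion of N\'eron--Ogg--Shafarevich type.
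With rational coefficients the compact type condition says that the monodromy is trivial,
but the integral condition is stronger, see Remark~\ref{rem:monodromy}.
It holds for \emph{every} semistable degeneration of surfaces with~$p_g = 0$ and~$\rH_1(X,\ZZ) = 0$, see Corollary~\ref{cor:genus-zero}.
This covers all degenerations of Barlow, Dolgachev and Lee--Park surfaces, including those with non-normal stable limit.

The closest earlier results concern isolated singularities.
Kuznetsov and Shinder~\cite{KS24} constructed smooth and proper families from nodal degenerations.
For surfaces with Wahl singularities, Hacking~\cite{Hac}, Kawamata~\cite{Kaw} and Tevelev--Urz\'ua~\cite{TU}
constructed exceptional bundles and semiorthogonal decompositions of the smoothings.
The role of negative K-theory as an obstruction was found by Kalck, Pavic and Shinder~\cite{KPS}.

\subsection{Absorption after gluing}

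Following~\cite{KS24} and~\cite{AK}, we obtain~$\cD$ by enlarging~$\Db(\cX)$
and then removing an admissible subcategory supported on the central fiber.
Section~\ref{sec:absorption} gives a general way to do this.
A functor from the derived category of a curve or a point that is fully faithful on singularity categories
can be given an admissible image by gluing constant categories to its target, see Proposition~\ref{prop:absorption}.

The idea of cancelling unwanted morphisms against a gluing bimodule comes from the exotic exceptional object of~\cite[\S4]{AK},
and the construction is related to the lax pullbacks of~\cite{LT}.
We use Thomason's theorem to produce exceptional collections, as Efimov does in~\cite{Ef}.

\subsection{Triple points}

To absorb all the singularities in this way, we need to decompose the singularity category of~$X_0$ into curves and points.
The triple points are the main difficulty. In Section~\ref{sec:webs} we prove that if~$\Delta$ is acyclic,
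then after a base change such a decomposition exists \emph{once finitely many exceptional objects are added}, see Theorem~\ref{thm:web}.

Like Pascaleff and Sibilla~\cite{PS}, we view the singularity category as a sheaf on the double locus.
An elementary collapse of~$\Delta$ changes it only by exceptional objects (Proposition~\ref{prop:collapse}).
This is not enough, since a contractible dual complex of a degeneration need not be collapsible~\cite{So}.
The key point is that a rational double curve can be cut in two under a purely homological assumption (Proposition~\ref{prop:cut}).
The proof uses the square of a Serre functor to interchange two semiorthogonal components along the cut.

\medskip

All categories are small, dg-enhanced and idempotent complete, functors are derived, and limits are homotopy limits.
We write~$\Phi^!$ for the right adjoint of~$\Phi$, $\bS$ for a Serre functor, $\fib$ for~$\Cone[-1]$,
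and~$\rK$ for nonconnective K-theory.
The ground field is~$\CC$ unless stated otherwise.

\section{Generalities about regular families}
\label{sec:regular}

In this section~$\kk$ is any field of characteristic zero, and~$R$ is the local ring of a smooth curve over~$\kk$ at a $\kk$-point.
Unadorned tensor products are taken over~$\kk$.

Given functors~$\alpha \colon \cT \to \cS$ and~$\beta \colon \cT' \to \cS$,
the triples~$(X, X', \alpha X \to \beta X')$ form a {\sf gluing} of~$\cT$ and~$\cT'$,
i.e., a category with a semiorthogonal decomposition into~$\cT$ and~$\cT'$.
The morphisms from~$(X,X')$ to~$(Y,Y')$ are given by
\begin{equation}
\label{eq:hom-gluing}
\RHom(X,Y) \times_{\RHom(\alpha X, \beta Y')} \RHom(X',Y').
\end{equation}

We will often use {\sf Thomason's theorem}~\cite{Th}:
an object belongs to a dense triangulated subcategory if and only if its class belongs to the Grothendieck group of that subcategory.
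By the localization sequence~\cite{Sch}, it follows that a Verdier quotient~$\cC/\cA$ is idempotent complete if~$\rK_{-1}(\cA) = 0$.

\subsection{Singularity categories}

For an $R$-linear category~$\cT = \Perf(A)$ set
\begin{equation*}
\cT_0 = \cT \otimes_R \kk,
\qquad
\Coh(\cT) = \Fun_R(\Db(\kk), \cT),
\end{equation*}
and let~$\Sg(\cT)$ be the idempotent completion of~$\Coh(\cT)/\cT_0$.
For~$\cT = \Db(\cX)$ these are~$\Perf(X_0)$, $\Db(X_0)$, and the idempotent completed singularity category of~$X_0$.
All three constructions preserve adjunctions and semiorthogonal decompositions.

We have~$\kk \otimes_R \kk = \kk[\eps]$ with~$\deg \eps = -1$,
and the monoidal category~$\Coh(\Db(\kk)) = \Db(\kk[\eps])$ is equivalent to~$\Perf(\kk[u])$ with~$\deg u = 2$, see~\cite[\S3]{Pr}.
Hence~$\Coh(\cT)$ is $\kk[u]$-linear. The cones of~$u$ generate~$\cT_0$, so
\begin{equation*}
\Sg(\cT) = \Coh(\cT) \otimes_{\kk[u]} \Lambda,
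\qquad\text{where}\quad \Lambda = \kk[u,u^{-1}].
\end{equation*}

A smooth and proper $\kk$-linear category~$\cB$ gives two $R$-linear categories.
One is the {\sf constant} category~$\cB_R = \cB \otimes R$.
The other is the {\sf vertical} category~$\cB$, on which~$R$ acts through~$\kk$.
For the latter we have~$\Sg(\cB) = \cB \otimes \Lambda$ and
\begin{equation*}
\Fun_R(\cB,\cT) = \cB^\opp \otimes \Coh(\cT) = \Coh(\cB^\opp \otimes \cT).
\end{equation*}
We identify functors with their kernels, and call a functor {\sf perfect} if it lies in~$\cB^\opp \otimes \cT_0$.

\begin{definition}
An $R$-linear category~$\cT$ is {\sf regular} if it is proper over~$R$ and both~$\cT$ and~$\Coh(\cT)$ are smooth over~$\kk$.
\end{definition}

Vertical categories are regular, and so are smooth and proper $R$-linear categories.
The category~$\Db(\cX)$ is regular because~$\Db(X_0)$ is smooth by~\cite[Theorem~6.3]{Lu}.

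\begin{lemma}
\label{lem:regular}
\begin{arenumerate}
\item
An $R$-linear functor between regular categories has both adjoints.
\item
Components of $R$-linear semiorthogonal decompositions of regular categories are regular,
and so are gluings defined by $R$-linear functors between regular categories.
\item
If~$\cT$ is regular and~$\Sg(\cT) = 0$, then~$\cT$ is smooth over~$R$.
\end{arenumerate}
\end{lemma}

\begin{proof}
(1) Let~$\cT = \Perf(A)$ be regular and let~$M$ be an $A$-module perfect over~$R$.
Since~$A$ is smooth over~$\kk$, the module~$M = M \otimes_A A$ is a summand of a finite extension of shifts of~$M \otimes A$,
so it is perfect over~$R \otimes A$.
Extension of scalars along~$R \otimes A \to A$ gives a perfect $A$-module that has~$M$ as a retract.
Thus~$M$ is perfect. The same applies to~$A^\opp$, so the adjoints are representable.

(2) By~(1) we may assume that one of the two gluing functors is the identity.
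Components of a smooth category are smooth, and a gluing of smooth categories along a perfect bimodule is smooth~\cite[Theorem~3.24]{LS}.
The bimodule of a functor with smooth source is perfect. We apply this to~$\cT$ and to~$\Coh(\cT)$.

(3) Put~$A^e = A^\opp \otimes_R A$. The diagonal of~$\Spec(R \otimes R)$ is a Cartier divisor with trivial conormal bundle,
so there is a triangle of $A^e$-modules
\begin{equation*}
P \to A \xrightarrow{\ v\ } A[2],
\qquad
P = A \otimes_{A^\opp \otimes A} A^e,
\end{equation*}
with~$P$ perfect. The module~$P_n = \fib(v^n)$ is an extension of the~$P[2j]$ with~$0 \le j < n$,
and~$A = \operatorname{colim} P_n$ because~$A$ is cohomologically bounded.
The complex~$\RHom(P,A)$ is perfect over~$R$, so the tower~$\RHom(P_n,A)$ stabilizes in each degree.
Hence each~$\HH^m(A/R)$ is a finitely generated $R$-module.

Its reduction modulo~$t$ embeds into~$\HH^m(\cT_0/\kk)$, which vanishes for~$m \gg 0$ since~$\cT_0 = \Coh(\cT)$ is smooth and proper.
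By Nakayama's lemma~$v^n = 0$ for~$n \gg 0$. Therefore~$A$ is a retract of the perfect module~$P_n$.
\end{proof}

\subsection{A vanishing in K-theory}

For a scheme~$U$ write~$U[\eps] = U \times \Spec \kk[\eps]$.

\begin{lemma}
\label{lem:eps}
Let~$U$ be a smooth quasiprojective variety of dimension at most~$2$.
Then~$\rK_i(U[\eps]) = 0$ for~$i < 0$.
If~$U$ is covered by two affine open subsets, then~$\rK_0(U[\eps]) = \rK_0(U)$.
\end{lemma}

\begin{proof}
The map~$\rK(U[\eps]) \to \rK(U)$ is split surjective.
If~$U$ is affine, its fiber has no homotopy in degrees~$\le 1$,
because a $1$-connective map of connective rings induces a $2$-connective map in K-theory~\cite[Lemma~2.4]{LT}.
By Mayer--Vietoris, if~$U$ is covered by~$n$ affine subsets, the fiber has no homotopy in degrees~$\le 2-n$.
We can always take~$n = 3$.
\end{proof}

\section{Absorption after gluing}
\label{sec:absorption}

In this section we show how to remove a component of a singularity category.
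We fix a point or a smooth projective curve~$B$ and consider the vertical category~$\cB = \Db(B)$.

\begin{lemma}
\label{lem:factor}
Let~$\cS$ be regular and let~$Q \colon \cB \to \cS$ be a perfect functor
whose class is in the image of~$\rK_0(\cB^\opp \otimes \cS) \to \rK_0(\cB^\opp \otimes \cS_0)$.
Then~$Q$ is a composition of $R$-linear functors
\begin{equation*}
\cB \xrightarrow{\ \pi \,=\, \id_\cB \otimes \pi'\ } \cE = \cB \otimes \cF \xrightarrow{\ \gamma\ } \cS,
\end{equation*}
where~$\cF$ is a proper $R$-linear category with a full exceptional collection over~$R$ and~$\pi' \colon \Db(\CC) \to \cF$.
In particular, $\cE$ is a gluing of copies of~$\cB_R$.
\end{lemma}

\begin{proof}
By Thomason's theorem, $Q$ is a one-sided twisted complex on the restrictions of objects~$G_1,\dots,G_m \in \cB^\opp \otimes \cS$.
Let~$\cF$ be generated by objects~$e_1,\dots,e_m$, where~$\RHom(e_i,e_j)$ is~$\RHom(G_i,G_j)$ for~$i<j$, is~$R$ for~$i=j$, and is zero for~$i>j$.
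The functor~$e_i \mapsto G_i$ defines~$\gamma$.
The twisted complex involves only morphisms with~$i<j$, so it lifts to an object~$\pi' \in \cF_0$.
\end{proof}

\begin{proposition}
\label{prop:absorption}
Let~$\cT$ be regular and let~$F \colon \cB \to \cT$ be an $R$-linear functor such that~$\Sg(F)$ is fully faithful.
Then there is a regular gluing~$\widetilde\cT$ of~$\cT$ with finitely many copies of~$\cB_R$ and an $R$-linear decomposition
\begin{equation*}
\widetilde\cT = \langle \cT', \cZ \rangle
\end{equation*}
such that~$\cZ_K = 0$ and~$\Sg(\cT')$ is equivalent to the orthogonal of the image of~$\Sg(F)$ in~$\Sg(\cT)$.
\end{proposition}

\begin{proof}
We will modify~$F$ until the cone of its adjunction unit has square zero.

\emph{Step 1: a correction in K-theory.}
The functor~$C = \Cone(\id \to F^!F)$ vanishes on singularity categories,
so it is a perfect complex on~$S[\eps]$, where~$S = B \times B$.
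If~$B$ is a curve, choose four distinct points~$x,x',y,y'$ and set~$\Pi = \{(x,y'),(x',y)\}$.
Then~$S \setminus \Pi$ is covered by the affine surfaces~$(B \setminus x) \times (B \setminus y)$ and~$(B \setminus x') \times (B \setminus y')$.
By Lemma~\ref{lem:eps} and the localization sequence, there is a perfect complex~$N$ on~$S[\eps]$ supported on~$\Pi$
such that~$[C] - [N]$ is pulled back from~$S$. If~$B$ is a point, this holds with~$N = 0$.
Lemma~\ref{lem:factor} gives
\begin{equation*}
C \oplus N[1] \cong \gamma_1\pi_1,
\qquad
\cB \xrightarrow{\ \pi_1\ } \cE_1 \xrightarrow{\ \gamma_1\ } \cB.
\end{equation*}

\emph{Step 2: the first gluing.}
Let~$\cT_1$ be the category of triples~$(X,e,\phi)$ with~$X \in \cT$, $e \in \cE_1$ and~$\phi \colon F^!X \to \gamma_1e$.
Let~$F_1 \colon \cB \to \cT_1$ be the left adjoint of the functor~$(X,e,\phi) \mapsto \fib(\phi)$, and define another functor by
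\begin{equation*}
F'_1 = (F,\ \pi_1,\ F^!F \to C \hookrightarrow \gamma_1\pi_1).
\end{equation*}
Then~$F_1^!F'_1 \cong \id \oplus N$.
The inclusion~$\alpha \colon \id \to F_1^!F'_1$ corresponds to a morphism~$f \colon F_1 \to F'_1$.

The projection~$q \colon \cT_1 \to \cT$ has right adjoint~$X \mapsto (X,0,0)$, so~$F_1^!q^! = F^!$ and~$qF_1 = F$.
The morphism~$q(f) \colon F \to F$ corresponds to the unit~$\id \to F^!F$, hence is the identity.
Thus~$\fib(f)$ takes values in~$\ker q = \cE_1$.
Since~$\cE_1$ is a gluing of constant categories, every functor~$\cB \to \cE_1$ satisfies the assumptions of Lemma~\ref{lem:factor}.
We obtain a triangle
\begin{equation}
\label{eq:f}
\gamma_2\pi \to F_1 \xrightarrow{\ f\ } F'_1,
\qquad
\cB \xrightarrow{\ \pi \,=\, \id_\cB \otimes \pi'\ } \cE_2 \xrightarrow{\ \gamma_2\ } \cT_1.
\end{equation}

\emph{Step 3: the second gluing.}
Let~$\eta \colon \id \to \pi^!\pi$ be the unit.
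The connecting morphism~$F'_1 \to \gamma_2\pi[1]$ of~\eqref{eq:f} corresponds by adjunction to a morphism~$F'_1\pi^! \to \gamma_2[1]$.
Denote its fiber by~$\gamma \colon \cE_2 \to \cT_1$. Comparing the two triangles, we obtain a cartesian square
\begin{equation}
\label{eq:square}
\begin{array}{ccc}
F_1 & \xrightarrow{\ f\ } & F'_1 \\
{\scriptstyle\psi}\big\downarrow\phantom{\scriptstyle\psi} && \phantom{\scriptstyle F'_1\eta}\big\downarrow{\scriptstyle F'_1\eta} \\
\gamma\pi & \longrightarrow & F'_1\pi^!\pi.
\end{array}
\end{equation}
Let~$\widetilde\cT$ be the category of triples~$(X,e,X \to \gamma e)$ with~$X \in \cT_1$ and~$e \in \cE_2$,
and let~$F_2 = (F_1,\pi,\psi) \colon \cB \to \widetilde\cT$. By~\eqref{eq:hom-gluing} and~\eqref{eq:square},
\begin{equation*}
F_2^!F_2 \cong F_1^!F_1 \times_{F_1^!\gamma\pi} \pi^!\pi \cong F_1^!F'_1 \times_{F_1^!F'_1\pi^!\pi} \pi^!\pi.
\end{equation*}
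The two maps in the last fiber product are~$F_1^!F'_1\eta$ and~$\alpha\pi^!\pi$,
and the unit of~$F_2$ is given by the square that expresses the naturality of~$\alpha$ with respect to~$\eta$.
Put~$J = \fib(\eta)$. Taking fibers over~$\pi^!\pi$, we find
\begin{equation*}
C_2 := \Cone(\id \to F_2^!F_2) \cong \Cone(\alpha J) \cong N \circ J.
\end{equation*}
The functor~$J$ has the form~$\id_\cB \otimes J'$, so it does not enlarge supports in~$B$.
The two projections of~$\Pi$ to~$B$ are disjoint. Hence~$C_2 \circ C_2 = 0$.

\emph{Step 4: the decomposition.}
Let~$\cZ$ be the thick subcategory generated by the image of~$F_2$, let~$\cT' = \cZ^\perp$, and let~$\tau = \Cone(F_2F_2^! \to \id)$.
We have~$F_2^!\tau \cong C_2F_2^![1]$, so~$F_2^!\tau^2 = 0$.
The fiber of~$X \to \tau^2X$ lies in~$\cZ$ for every~$X$.
Therefore~$\widetilde\cT = \langle \cT', \cZ \rangle$, and~$\tau^2$ is the projection onto~$\cT'$.
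Since~$\cB_K = 0$, we have~$\cZ_K = 0$.

Finally, $\Sg(\cE_i) = 0$, so the projection~$\widetilde\cT \to \cT$ is an equivalence on singularity categories.
It takes~$F_2$ to~$F$. Hence~$\Sg(\tau)$ is the projection onto the orthogonal of the image of~$\Sg(F)$, and so is~$\Sg(\tau^2)$.
\end{proof}

\section{Singularity categories of normal crossing surfaces}
\label{sec:webs}

In this section all categories and functors are linear over the graded field~$\Lambda$.
For a smooth variety~$U$ we write~$\DL(U) = \Db(U) \otimes \Lambda$.

\subsection{Stable equivalence}

An {\sf augmentation} of~$\cC$ is a gluing of~$\cC$ with a finite exceptional collection
whose members have finite-dimensional morphisms to and from all objects.
{\sf Stable equivalence}, denoted~$\approx$, is the equivalence relation generated by augmentation.
It preserves the property of being smooth and proper.

Two augmentations of a smooth and proper category have a common augmentation, obtained by gluing both collections.
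So stably equivalent smooth and proper categories have a common augmentation.
It follows that if~$\cC = \langle \cC_1,\cC_2 \rangle$ is smooth and proper and~$\cC_2 \approx 0$, then~$\cC \approx \cC_1$.

\begin{lemma}
\label{lem:unglue}
Let~$(U_1,x_1)$ and~$(U_2,x_2)$ be pointed smooth affine curves.
Let~$\cG$ be a gluing of~$\DL(U_1)$ and~$\DL(U_2)$ along a bimodule with finite-dimensional cohomology supported at~$(x_1,x_2)$.
Let~$\cW = \DL(U_1 \setminus x_1) \oplus \DL(U_2 \setminus x_2)$. Then for any functor~$\cR \to \cW$ we have
\begin{equation*}
\cR \times_\cW \cG \approx \cR \times_\cW \DL(U_1 \sqcup U_2).
\end{equation*}
\end{lemma}

\begin{proof}
Write~$\cG$ as the category of triples~$(a_1,a_2,\theta a_1 \to a_2)$,
where the kernel of~$\theta$ is supported at the point~$x = (x_1,x_2)$ of~$S = U_1 \times U_2$.
Lemma~\ref{lem:eps}, applied to~$S$ and~$S \setminus x$, shows that~$\rK_{-1}$ of~$S[\eps]$ with support at~$x$ vanishes.
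So the kernel lifts to a coherent complex on~$S[\eps]$ supported at~$x$.
Hence it is a finite extension of shifts of~$\cO_{x_1} \boxtimes \cO_{x_2}$.

As in Lemma~\ref{lem:factor}, we obtain a factorization~$\theta = \theta_2\theta_1$ through a proper category~$\cF$ with a full exceptional collection,
where the kernel of~$\theta_i$ is supported at~$x_i$.
Consider the category of diagrams
\begin{equation*}
(a_1,\ e,\ a_2,\ \theta_1a_1 \to e,\ \theta_2e \to a_2), \qquad e \in \cF.
\end{equation*}
It has one semiorthogonal decomposition into~$\cG = \{\theta_1a_1 \cong e\}$ and~$\cF = \{(0,e,0)\}$.
It has another into~$\DL(U_1 \sqcup U_2) = \{e = 0\}$ and~$\cF = \{(0,e,\theta_2e)\}$.
Both copies of~$\cF$ vanish in~$\cW$ and have finite-dimensional morphisms to and from all objects.
The fiber product with~$\cR$ is therefore a common augmentation.
\end{proof}

\subsection{Webs}

We first record the local facts that we need.

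\begin{lemma}
\label{lem:formal}
Let~$U$ be a smooth connected affine curve.
\begin{arenumerate}
\item
A category generated by an object with graded endomorphism algebra~$\cO(U) \otimes \Lambda$ is equivalent to~$\DL(U)$.
\item
An autoequivalence of~$\DL(U)$ that preserves supports is a line bundle twist composed with a shift.
\item
Every endomorphism of degree~$0$ of the identity functor of~$\DL(U)$ is given by a function on~$U$.
\end{arenumerate}
\end{lemma}

\begin{proof}
We have~$\HH^n(\cO(U)) = 0$ for~$n \ge 2$. This gives~(3).
It also shows that the algebra~$\cO(U) \otimes \Lambda$ is intrinsically formal, which gives~(1),
and that its $A_\infty$-automorphisms are determined by their action on cohomology.
Every object of~$\DL(U)$ is a sum of shifts of sheaves, so an autoequivalence takes~$\cO_U$ to a shift of a line bundle.
If it preserves supports, it induces the identity of~$\cO(U)$. This proves~(2).
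\end{proof}

Let~$V \subset \cX$ be a small affine neighborhood of a triple point~$p$, with \'etale coordinates~$x,y,z$ such that~$t = xyz$.
The singularity categories of the open subsets of~$V$ form a Zariski sheaf on the union of the three axes, see~\cite{Pr,PS}.
We call this sheaf a {\sf local model}.
Its objects are summands of matrix factorizations of~$xyz$, and its morphism modules are annihilated by the partial derivatives~$yz, xz, xy$.
For~$G_x = \cO_V/(x)$, $G_y = \cO_V/(y)$ and~$G_z = \cO_V/(z)$ a direct computation gives
\begin{equation}
\label{eq:local}
\begin{aligned}
\Hom^0(G_x,G_x) &= \cO(V)/(x,yz), \qquad & \Hom^1(G_x,G_x) &= 0, \\
\Hom^1(G_x,G_y) &= \cO(V)/(x,y), & \Hom^0(G_x,G_y) &= 0,
\end{aligned}
\end{equation}
and similarly for the other pairs.
The generator~$G_x \to G_y[1]$ has cone~$G_z$, and its composition with the generator in the opposite direction is~$\pm z$.

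At a point where~$t = xy$, the object~$G_x$ generates the singularity category,
because that category is generated by sheaves on the singular locus~\cite[Proposition~2.7]{O11}.
So Lemma~\ref{lem:formal}(1) applies there.

\begin{definition}
A {\sf web} is a pair~$(Z,\cM)$ of the following kind.
First, $Z$ is a reduced projective curve with smooth components whose singular points are triple points.
Second, $\cM$ is a Zariski sheaf of categories on~$Z$, identified on the smooth locus with~$U \mapsto \DL(U)$.
Finally, near each triple point~$(Z,\cM)$ is isomorphic to a local model.
\end{definition}

By Lemma~\ref{lem:formal}, the action of functions on a local model agrees with their action on the smooth locus.
Therefore the sheaves~$\cHom^i(X,Y)$ are coherent $\cO_Z$-modules, and over any open~$W \subset Z$ there is an exact sequence
\begin{equation}
\label{eq:local-global}
0 \to \rH^1(W,\cHom^{i-1}(X,Y)) \to \Hom^i(X,Y) \to \rH^0(W,\cHom^i(X,Y)) \to 0.
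\end{equation}
In particular, $\cM(Z)$ is proper.

Restriction to the complement of a finite set is a Verdier localization up to direct summands.
Indeed, this holds in each chart, and objects with finite support extend by zero.
After the triple points are removed, the components are disjoint, so the same is true for restriction to any open subset of the smooth locus.

An object of~$\cM$ has a rank on each component of~$Z$, defined as the even rank minus the odd rank.
By~\eqref{eq:local}, the rank vectors of~$G_x,G_y,G_z$ span the kernel of a linear form~$\delta_p(r) = \pm r_1 \pm r_2 \pm r_3$
in the ranks on the three branches at~$p$.
We call a web {\sf acyclic} if for each component~$D$ the map
\begin{equation*}
\ZZ^{\{\text{components}\}} \to \ZZ^{\{\text{triple points}\}} \oplus \ZZ,
\qquad
r \mapsto \big((\delta_p(r))_p,\ r(D)\big)
\end{equation*}
is surjective.

\begin{lemma}
\label{lem:geometric-web}
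If~$\cX$ is a semistable family of surfaces, then~$\Sg(\Db(\cX)) = \cM(Z)$ for a web with~$Z = \Sing(X_0)$.
If~$\rH^2(\Delta,\ZZ) = 0$, this web is acyclic.
\end{lemma}

\begin{proof}
Let~$\cM$ be the sheaf of singularity categories. For each double curve~$D$ choose a component~$Y \supset D$ of~$X_0$.
The part of~$D$ outside the triple points is covered by two affine charts.
By Lemma~\ref{lem:formal}(1) and~(2), the generator~$\cO_Y$ identifies~$\cM$ with~$\DL$ there.

These choices orient the edges of~$\Delta$. The rank vector of~$\cO_Y$ is the coboundary of a vertex, up to sign,
so the forms~$\delta_p$ are the components of the coboundary map~$C^1(\Delta) \to C^2(\Delta)$.
This map is surjective, and the coboundary of an end of an edge takes the value~$\pm 1$ on that edge.
\end{proof}

\subsection{Collapsing and cutting}

We now describe two operations on webs that preserve the stable equivalence class.

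\begin{proposition}
\label{prop:collapse}
Let~$\ell \subset Z$ be a rational component that contains exactly one triple point~$p$.
Let~$(Z',\cM')$ be the web obtained by deleting~$\ell$ and separating the other two branches at~$p$.
Then~$\cM(Z) \approx \cM'(Z')$. If~$(Z,\cM)$ is acyclic, so is~$(Z',\cM')$.
\end{proposition}

\begin{proof}
In the local model at~$p$, let~$\ell$ be the branch~$x = y = 0$, and set
\begin{equation*}
U_1 = \{x = z = 0\}, \qquad U_2 = \{y = z = 0\}, \qquad W = U_1 \cup U_2 \cup \ell.
\end{equation*}
Extend~$G_x$ and~$G_y$ to~$W$ as shifts of line bundles on~$\ell \setminus p$.
By~\eqref{eq:local}, the sheaves~$\cHom^1(G_x,G_y)$ and~$\cHom^1(G_y,G_x)$ are line bundles on~$\ell$ with tensor product~$\cO_\ell(-p)$.
Twisting~$G_y$ at a point of~$\ell$ outside the chart, we may assume that they are~$\cO_\ell$ and~$\cO_\ell(-1)$.

By~\eqref{eq:local-global}, the endomorphism algebras of~$G_x$ and~$G_y$ are~$\cO(U_1) \otimes \Lambda$ and~$\cO(U_2) \otimes \Lambda$.
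There are no morphisms from~$G_y$ to~$G_x$, and those from~$G_x$ to~$G_y$ form a one-dimensional space supported at~$(p,p)$.
Thus~$G_x$ and~$G_y$ generate a category~$\cG \subset \cM(W)$ as in Lemma~\ref{lem:unglue}.

We claim that~$\cG = \cM(W)$.
For every~$X$ the modules~$\Hom^\bullet(G_x,X)$ and~$\Hom^\bullet(G_y,X)$ are finitely generated, so~$\cG$ is right admissible.
Let~$X \in \cG^\perp$. The sheaves~$\cHom^i(G_x,X)$ and~$\cHom^i(G_y,X)$ have no cohomology on~$W$,
so they are sums of copies of~$\cO_\ell(-1)$.
The nonzero morphism~$G_x \to G_y[1]$ induces maps between these sheaves that are generically isomorphisms, hence isomorphisms.
Therefore~$\cHom^\bullet(G_z,X) = 0$ near~$p$.
The residue field at~$p$ is the Koszul complex of~$G_z$ with respect to~$x,y$, so~$X$ vanishes near~$p$.
Then the sheaves above are zero, and so~$X = 0$.

It remains to apply Lemma~\ref{lem:unglue} with~$\cR = \cM(Z \setminus \ell)$.
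The last assertion holds because~$r(\ell)$ occurs only in~$\delta_p$.
\end{proof}

Now let~$\ell \subset Z$ be a rational component with exactly two triple points, which we place at~$z = 0$ and~$z = \infty$.
Replace~$\ell$ by two disjoint copies~$\ell_+$ and~$\ell_-$ of~$\P^1$,
the first attached to the rest of~$Z$ only at~$0$ and the second only at~$\infty$.
Keeping the same local models, we obtain the {\sf cut} web~$(Z',\cN)$. It is acyclic if~$(Z,\cM)$ is.

\begin{proposition}
\label{prop:cut}
If~$(Z,\cM)$ is acyclic and~$\cN(Z')$ is smooth, then~$\cM(Z) \approx \cN(Z')$.
\end{proposition}

\begin{proof}
Let~$T = \P^1 \setminus \{0,\infty\}$ and put
\begin{equation*}
\cV = \DL(T), \qquad \cL_+ = \DL(\P^1 \setminus \infty), \qquad \cL_- = \DL(\P^1 \setminus 0).
\end{equation*}
Let~$\cU$ be the category of sections of~$\cN$ outside the two points~$\infty \in \ell_+$ and~$0 \in \ell_-$.
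Restriction to the two copies of~$T$ gives functors~$r_\pm \colon \cU \to \cV$, and~$\cM(Z)$ is their equalizer.

\emph{Step 1: functors from~$\P^1$.}
By acyclicity there is a rank vector on~$Z'$, annihilated by all~$\delta_p$, with~$r(\ell_+) = 1$ and~$r(\ell_-) = 0$.
Indeed, choose a vector on~$Z$ that vanishes on~$\ell$, has~$\delta_p = \mp 1$ at~$p = 0$ and has~$\delta_p = 0$ elsewhere, and then add~$1$ on~$\ell_+$.

Take an object with these ranks on the smooth locus of~$Z'$, equal to~$\cO$ on~$\ell_+$ and to~$0$ on~$\ell_-$.
It extends over each triple point by Thomason's theorem,
since~$G_x,G_y,G_z$ and the skyscraper sheaves generate the kernel of~$\delta_p$ in the Grothendieck group of the punctured chart.
Let~$E \in \cN(Z')$ be the extension, and let~$\iota \colon E' \to E$ be the fiber of~$E \to \cO_\infty$, where~$\infty \in \ell_+$.

Consider the function equal to~$z$ on~$\ell_+$ and to~$0$ on the other components. It is regular outside~$\infty \in \ell_+$.
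By~\eqref{eq:local-global}, multiplication by it lifts to a morphism~$\zeta \colon E' \to E$.
The pair~$(\iota,\zeta)$ is a representation of the Kronecker quiver, so it defines a functor
\begin{equation*}
\bar\Phi_+ \colon \DL(\P^1) \to \cN(Z').
\end{equation*}
Over~$\ell_+ \setminus 0$ this functor is the restriction, and over~$\ell_- \setminus \infty$ it vanishes.
Moreover, $\bar\Phi_+(\cO_a) \cong \cO_a$ for all~$a \ne 0$.
For~$a = \infty$ this is the definition of~$E'$, and otherwise~$\zeta - a\iota$ is invertible away from the point~$a \in \ell_+$.
So~$\bar\Phi_+$ descends to a functor~$\Phi_+ \colon \cL_+ \to \cU$.
We define~$\bar\Phi_-$ and~$\Phi_- \colon \cL_- \to \cU$ symmetrically.

\emph{Step 2: an auxiliary gluing.}
For a functor~$\Phi \colon \cL \to \cC$ let~$\cC[\Phi]$ be the category of diagrams~$(l_1 \to l_2,\ \Phi l_2 \to c)$,
with~$l_i \in \cL$ and~$c \in \cC$. It has a semiorthogonal decomposition
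\begin{equation}
\label{eq:c-phi}
\cC[\Phi] = \langle \cL' \oplus \cC,\ \cL'' \rangle,
\qquad
\cL' = \{(l,0,0)\}, \quad \cC = \{(0,0,c)\}, \quad \cL'' = \{(0,l,\Phi l)\}.
\end{equation}
In particular, $\cV[\id] = \cV \otimes \cA$, where~$\cA$ is the derived category of the quiver~$\bullet \to \bullet \to \bullet$.
Here the three subcategories in~\eqref{eq:c-phi} correspond to the representations
\begin{equation*}
s_1 = (\CC,0,0), \qquad s_3 = (0,0,\CC), \qquad d = (0,\CC,\CC).
\end{equation*}
The Serre functor of~$\cA$ takes projectives to injectives, which gives
\begin{equation}
\label{eq:serre-a3}
\bS_\cA^2(s_3) \cong s_1, \qquad \bS_\cA^2(s_1) \cong s_3[2], \qquad \bS_\cA^2(d) \cong d[1].
\end{equation}

\emph{Step 3: the Serre functor.}
The category~$\cN_+ = \cN(Z')[\bar\Phi_+]$ is smooth and proper. It has restriction functors
\begin{equation*}
\bar\rho \colon \cN_+ \to \DL(\ell_+ \setminus 0) \otimes \cA,
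\qquad
\bar r \colon \cN_+ \to \DL(\ell_- \setminus \infty).
\end{equation*}
By Step~1, it contains objects~$\cO_a \otimes w$ for~$a \in \ell_+ \setminus 0$ and~$w \in \cA$,
and objects~$\cO_b = (0,0,\cO_b)$ for~$b \in \ell_- \setminus \infty$.
By~\eqref{eq:hom-gluing}, morphisms to and from these objects can be computed after applying~$\bar\rho$ and~$\bar r$, respectively.
Local duality now gives
\begin{equation}
\label{eq:serre-points}
\bS(\cO_a \otimes w) \cong \cO_a \otimes \bS_\cA(w)[1],
\qquad
\bS(\cO_b) \cong \cO_b[1].
\end{equation}

Up to direct summands, $\cU[\Phi_+]$ is the quotient of~$\cN_+$ by these objects for~$a = \infty$ and~$b = 0$.
Its restriction functors~$\rho_+ \colon \cU[\Phi_+] \to \cV \otimes \cA$ and~$r_- \colon \cU[\Phi_+] \to \cV$ are again localizations up to summands.
Their kernels are the orthogonals of the objects with~$a \in T$ and~$b \in T$, respectively.
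By~\eqref{eq:serre-points}, $\bS^2$ induces an autoequivalence~$\Sigma$ of~$\cU[\Phi_+]$
and compatible autoequivalences of~$\cV \otimes \cA$ and~$\cV$.

For an exceptional object~$w$, the subcategory~$\cV \otimes w$ is the left orthogonal of all~$\cO_a \otimes w'$ with~$w' \in w^\perp$.
So by~\eqref{eq:serre-a3} the induced autoequivalence interchanges~$\cV \otimes s_1$ with~$\cV \otimes s_3$ and preserves~$\cV \otimes d$.
All the resulting equivalences between copies of~$\cV$ preserve supports. Since~$\Pic(T) = 0$, they are shifts by Lemma~\ref{lem:formal}.

\emph{Step 4: two decompositions.}
View~$\Phi_-$ as a functor to~$\cU \subset \cU[\Phi_+]$, and set~$\widehat\cU = \cU[\Phi_+][\Phi_-]$. Its objects are diagrams
\begin{equation*}
(l_1^+ \to l_2^+,\ \ l_1^- \to l_2^-,\ \ \Phi_+l_2^+ \oplus \Phi_-l_2^- \to c).
\end{equation*}
The diagrams~$l_1^\pm \to l_2^\pm \to r_\pm c$ over~$T$ define two functors~$\rho_\pm \colon \widehat\cU \to \cV \otimes \cA$.
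Let~$\widehat\cM$ be their equalizer.
The functors~$\Phi_\pm$ patch to a functor~$\Psi \colon \DL(\P^1) \to \cM(Z)$, and~$\widehat\cM = \cM(Z)[\Psi]$.
Thus~$\widehat\cM$ is proper and is an augmentation of~$\cM(Z)$.

On the other hand, we can use~\eqref{eq:c-phi} for~$\Phi_-$ together with the image under~$\Sigma$ of~\eqref{eq:c-phi} for~$\Phi_+$. This gives
\begin{equation}
\label{eq:second-sod}
\widehat\cU = \big\langle \cL'_- \oplus \Sigma\cL'_+ \oplus \Sigma\cU,\ \cG \big\rangle,
\qquad
\cG = \langle \Sigma\cL''_+, \cL''_- \rangle.
\end{equation}
By Step~3, the functors~$\rho_\pm$ map each of these five categories to~$\cV \otimes w$, with~$w$ as follows:
\begin{equation*}
\begin{array}{c|ccc|cc}
& \cL'_- & \Sigma\cL'_+ & \Sigma\cU & \Sigma\cL''_+ & \cL''_- \\ \hline
\rho_+ & 0 & s_3 & s_1 & d & 0 \\
\rho_- & s_1 & 0 & s_3 & 0 & d
\end{array}
\end{equation*}
Each nonzero entry is the natural restriction functor, up to a shift.
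So both functors take~\eqref{eq:second-sod} to the decomposition~\eqref{eq:c-phi} of~$\cV \otimes \cA$.
The equalizer therefore decomposes as~$\widehat\cM = \langle \cM_1,\cM_2 \rangle$.

The first three columns show that~$\cM_1$ is obtained from~$\cU$ by attaching~$\cL_-$ along~$r_+$ and~$\cL_+$ along~$r_-$.
Hence~$\cM_1 \simeq \cN(Z')$.

Consider the gluing bimodule of~$\cG$, which is~$\RHom(\Sigma l, \Phi_-l')$ for~$l \in \cL''_+$ and~$l' \in \cL_-$.
For generators~$l$ and~$l'$, the two arguments lift to objects of~$\cN_+$ annihilated by~$\bar r$ and~$\bar\rho$, respectively.
Each of the two orthogonal subcategories by which we divided~$\cN_+$ is completely orthogonal to one of these lifts.
So the morphisms can be computed in~$\cN_+$, and they are finite-dimensional.
They vanish if~$l$ or~$l'$ is a skyscraper sheaf at a point of~$T$, so the bimodule is supported at~$(0,\infty)$.
Lemma~\ref{lem:unglue} with~$\cR = \cV$ now gives~$\cM_2 \approx \DL(\P^1) \approx 0$.

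Thus~$\widehat\cM$ is proper and has smooth components, hence is smooth. We conclude that~$\cM(Z) \approx \widehat\cM \approx \cN(Z')$.
\end{proof}

\begin{theorem}
\label{thm:web}
Let~$(Z,\cM)$ be an acyclic web in which every triple point lies on a rational component with at most two triple points.
Then~$\cM(Z)$ is smooth and proper, and some augmentation of it has a semiorthogonal decomposition into categories~$\DL(B_i)$,
where each~$B_i$ is a point or a component of~$Z$.
\end{theorem}

\begin{proof}
We use induction on the number of triple points. If there are none, $\cM(Z) = \DL(Z)$.
Otherwise let~$\ell$ be a rational component with one or two triple points.
If it has one, collapse it by Proposition~\ref{prop:collapse} and apply the induction hypothesis.

If it has two, cut it and collapse~$\ell_+$. The resulting web satisfies the assumptions and has fewer triple points.
So the conclusion holds for it, and by Proposition~\ref{prop:collapse} for the cut web as well.
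In particular~$\cN(Z')$ is smooth, and Proposition~\ref{prop:cut} applies.
The new components are rational, so they contribute only exceptional objects.
\end{proof}

\section{Compact type degenerations}
\label{sec:compact}

In this section~$\cX$ is a {\sf semistable family of surfaces}.
This means that~$\cX$ is regular, flat and projective over~$R$,
and~$X_0 = \bigcup Y_v$ is a connected reduced simple normal crossing surface.
We order the components. Alternating sums of restrictions then define differentials~$\mathsf{d}$ on cohomology, Picard schemes and K-theory of~$X^{(\bullet)}$.

\begin{definition}
The surface~$X_0$ is {\sf of compact type} if~$\Delta$ is acyclic over~$\ZZ$
and the homomorphism of group schemes~$\mathsf{d} \colon \Pic(X^{(0)}) \to \Pic(X^{(1)})$ has a homomorphic section.
\end{definition}

For a divisor~$\Gamma$ on~$Y_v$ put
\begin{equation*}
\lambda(\Gamma) = \sum_e (\Gamma \cdot D_e)\, e \in C_1(\Delta),
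\end{equation*}
where~$e$ runs over the edges at~$v$, oriented away from~$v$, and~$D_e$ is the corresponding double curve.
The condition on Picard schemes says that~$\mathsf{d}$ has a section on~$\Pic^0$ and that~$\lambda \colon \NS(X^{(0)}) \to C_1(\Delta)$ is surjective.

\subsection{Base change}

A {\sf base change} is a local extension~$R \subset R'$ of local rings of smooth curves.
Let~$n$ be its ramification index.
Then~$\cX_{R'}$ has a standard projective toroidal resolution~$\cX_n$, which is semistable, see~\cite{KKMS,Fr}.
Its dual complex is obtained by dividing each edge of~$\Delta$ into~$n$ edges and each triangle into~$n^2$ triangles.
The new components are~$n-1$ ruled surfaces over each~$D_e$ and rational surfaces over the triple points.
The double curves are~$n$ copies of each~$D_e$ and, over the triple points, rational curves that contain two triple points each.

\begin{lemma}
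\label{lem:boundaries}
If~$\rH^2(\Delta,\ZZ) = 0$, the image of~$\lambda$ contains all boundaries.
\end{lemma}

\begin{proof}
Identify chains with cochains, and let~$e$ be an edge from~$v$ to~$w$.
The sum of the self-intersections of~$D_e$ on~$Y_v$ and~$Y_w$ is minus the number of triple points on~$D_e$. This gives
\begin{equation*}
\lambda(D_e \subset Y_v) - \lambda(D_e \subset Y_w) = -\partial\delta e.
\end{equation*}
The coboundary~$\delta \colon C^1(\Delta) \to C^2(\Delta)$ is surjective by assumption.
\end{proof}

\begin{lemma}
\label{lem:base-change}
If~$X_0$ is of compact type, so is the central fiber of~$\cX_2$.
If the central fiber of some~$\cX_n$ is of compact type, so is~$X_0$.
\end{lemma}

\begin{proof}
Subdivision does not affect acyclicity.
Let~$J_e = \Pic^0(D_e)$. The ruled surfaces over~$D_e$ contribute~$J_e^{n-1}$ to the source of~$\mathsf{d}$,
and this maps isomorphically onto the kernel of the sum~$J_e^n \to J_e$, for suitable orientations.
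So the condition on~$\Pic^0$ is not affected either.
It remains to compare the maps~$\lambda$ when~$\Delta$ is acyclic. By Lemma~\ref{lem:boundaries}, their images contain all cycles.

Let~$n = 2$ and assume that~$\lambda$ is surjective for~$\cX$. Denote by~$m_e$ the midpoint of~$e = [v,w]$.
A fiber of the ruled surface over~$D_e$ maps to~$[m_e,v] + [m_e,w]$.
A divisor on~$X^{(0)}$ that maps to~$e$ for~$\cX$ maps, for~$\cX_2$, to~$[v,m_e]$ modulo the images of such fibers.
So all halves of the edges of~$\Delta$ are in the image.
They form a connected graph through all vertices, and together with the cycles they generate all $1$-chains.

Conversely, note that for any $1$-cycle~$\Gamma$ on~$X^{(0)}$ we have
\begin{equation*}
\partial\lambda(\Gamma) = \sum_w (\Gamma \cdot Y_w)\, [w].
\end{equation*}
Assume that~$\lambda$ is surjective for~$\cX_n$. Choose a $1$-cycle~$\Gamma'$ that maps to one of the~$n$ segments of an edge~$e$ of~$\Delta$.
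The pullback of~$Y_w$ to~$\cX_n$ contains each component with multiplicity equal to~$n$ times its barycentric coordinate at~$w$.
By the projection formula, the pushforward~$\Gamma$ of~$\Gamma'$ satisfies~$\partial\lambda(\Gamma) = \partial e$.
Hence~$e$ is in the image of~$\lambda$.
\end{proof}

\subsection{Negative K-theory of the central fiber}

\begin{lemma}
\label{lem:descent}
Let~$B$ be a point or a smooth projective curve over a field extension of~$\CC$,
and let~$\rK_q^\bullet$ be the complex~$\rK_q(X^{(\bullet)} \times B)$.
Then~$\rK_{-2}(X_0 \times B) \cong \rH^2(\rK_0^\bullet)$, and there is an exact sequence
\begin{equation*}
\rH^2(\rK_1^\bullet) \to \rK_{-1}(X_0 \times B) \to \rH^1(\rK_0^\bullet) \to 0.
\end{equation*}
\end{lemma}

\begin{proof}
Consider the map from~$\rK(X_0 \times B)$ to the totalization of~$\rK(X^{(\bullet)} \times B)$.
By Zariski descent, its fiber is the spectrum of sections of a sheaf~$\cF$ supported on~$\Sing(X_0) \times B$.
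For a ring with two ideals that intersect trivially, the birelative K-groups vanish in degrees~$\le 1$;
this is the Mayer--Vietoris theorem of Bass and Milnor, see~\cite[III.4.3, III.5.8]{We}.
Hence the stalks of~$\cF$ at double points have no homotopy in degrees~$\le 1$.

At a triple point we apply this theorem three times: to~$Y_1 \cup (Y_2 \cup Y_3)$, to~$Y_2 \cup Y_3$, and to~$Y_1 \cap (Y_2 \cup Y_3)$.
The last contribution is shifted by one, so the stalks have no homotopy in degrees~$\le 0$.
Thus~$\pi_q\cF = 0$ for~$q \le 0$, the support of~$\pi_1\cF$ has dimension at most~$1$, and all supports have dimension at most~$2$.
So~$\rH^p(\pi_q\cF) = 0$ for~$q < p$, and our map is an isomorphism in negative degrees.
It remains to use the spectral sequence of the totalization and the vanishing of negative K-theory of smooth varieties.
\end{proof}

\begin{proposition}
\label{prop:k-vanishing}
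If~$X_0$ is of compact type, then~$\rK_{-1}(X_0 \times B) = 0$ whenever~$B$ is a point or a smooth projective complex curve.
\end{proposition}

\begin{proof}
The group~$\rH^2(\rK_1^\bullet)$ is a quotient of~$\rH^2(\Delta,\rK_1(B)) = 0$. We must show that~$\rH^1(\rK_0^\bullet) = 0$.

Choose maps~$h_0 \colon C^1(\Delta) \to C^0(\Delta)$ and~$h' \colon C^2(\Delta) \to C^1(\Delta)$ with~$\delta h_0 + h'\delta = \id$.
Choose sections~$h_1$ and~$h_2$ of~$\mathsf{d}$ on~$\Pic^0$ and on N\'eron--Severi groups.
There is a line bundle~$L$ on~$X^{(1)} \times X^{(0)}$ such that~$c_1(L)$ acts on~$\rH^i(X^{(1)},\ZZ)$ as~$h_i$ for~$i = 0,1,2$.
Its three K\"unneth components are given by divisors~$\{\mathrm{pt}\} \times Y_v$, by the pullback of a Poincar\'e bundle, and by divisors~$D_e \times \Gamma$.

Let~$h = [L] - [\cO]$, viewed as a correspondence in K-theory.
View~$h'$ as the correspondence from~$X^{(2)}$ to~$X^{(1)}$ given by multiples of structure sheaves. Then
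\begin{equation*}
\nu = \id - \mathsf{d}h - h'\mathsf{d} \in \rK_0(X^{(1)} \times X^{(1)})
\end{equation*}
has rank zero and homologically trivial first Chern class.
Its determinant is therefore an exterior product on each component, and so~$\nu = \sum a_i \boxtimes b_i$.
Numerically~$\nu$ is a zero-cycle, so~$\nu^2$ acts by zero on the numerical Grothendieck group of~$X^{(1)}$.
The correspondence~$\nu^4$ is a combination of the~$a_i \boxtimes b_j$ with coefficients~$\chi(\nu^2(b_i) \otimes a_j) = 0$. Thus~$\nu^4 = 0$.

If~$c \in \rK_0^1$ is a cocycle, then~$\nu c = c - \mathsf{d}hc$ is a cohomologous cocycle. Hence~$c$ is cohomologous to~$\nu^4c = 0$.
\end{proof}

\subsection{Smooth categorical models}

We can now prove the main result of the paper.

\begin{theorem}
\label{thm:main}
For a semistable family of surfaces~$\cX$ over~$R$ the following are equivalent.
\begin{arenumerate}
\item
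The central fiber~$X_0$ is of compact type.
\item
For~$K' = K(\sqrt{t})$ the surface~$X_{K'}$ has a smooth categorical model~$\cD$ with
\begin{equation*}
\cD_{K'} = \langle \Db(X_{K'}), \Db(B_{1,K'}), \dots, \Db(B_{m,K'}) \rangle,
\end{equation*}
where each~$B_i$ is a point or a double curve of~$X_0$.
\item
The surface~$X_K$ has a smooth categorical model after some base change.
\end{arenumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2).
Replace~$\cX$ by~$\cX_2$. By Lemma~\ref{lem:base-change} the central fiber is still of compact type,
and now every triple point lies on a rational double curve with two triple points.
By Lemma~\ref{lem:geometric-web} and Theorem~\ref{thm:web} there is an augmentation with two decompositions
\begin{equation}
\label{eq:two-sods}
\langle \Sg(\Db(\cX)), E_1, \dots, E_k \rangle = \langle \DL(B'_1), \dots, \DL(B'_l) \rangle.
\end{equation}
Here each~$B'_i$ is a point or a double curve of the original~$X_0$, since a rational curve may be replaced by two points.

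Consider the following property of a regular category~$\cT$:
\begin{equation}
\label{eq:star}
\rK_{-1}(\Db(B) \otimes \cT_0) = 0
\quad\text{if~$B$ is a point or a smooth projective curve.}
\end{equation}
It implies that every functor~$\DL(B) \to \Sg(\cT)$ lifts to an $R$-linear functor~$\Db(B) \to \cT$.
It holds for a semiorthogonal decomposition if and only if it holds for the components.
It holds for~$\Db(\cX)$ by Proposition~\ref{prop:k-vanishing}, for the vertical category~$\Db(\CC)$ by Lemma~\ref{lem:eps},
and for constant curves and points by smoothness.

The object~$E_1$ is glued to~$\Sg(\Db(\cX))$ along an object, i.e., along a functor from~$\DL(\mathrm{pt})$.
Lift this functor and use the lift to glue the vertical category~$\Db(\CC)$ to~$\Db(\cX)$. Repeat this for~$E_2,\dots,E_k$.
We obtain a regular category~$\cT \supset \Db(\cX)$ that satisfies~\eqref{eq:star},
has generic fiber~$\Db(X_K)$, and has singularity category~\eqref{eq:two-sods}.

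Now lift the embedding of~$\DL(B'_l)$ and apply Proposition~\ref{prop:absorption}.
The resulting category~$\cT'$ is regular, satisfies~\eqref{eq:star}, and has
\begin{equation*}
\Sg(\cT') \simeq \langle \DL(B'_1), \dots, \DL(B'_{l-1}) \rangle.
\end{equation*}
The composition~$\cT \to \widetilde\cT \to \cT'$ is fully faithful over~$K$,
and~$\cT'_K = \widetilde\cT_K$ is a gluing of~$\cT_K$ with copies of~$\Db(B'_{l,K})$.
After~$l$ such steps we reach a regular category~$\cD$ with~$\Sg(\cD) = 0$.
It is smooth and proper over~$R$ by Lemma~\ref{lem:regular}(3), and mutations put~$\cD_K$ into the required form.

(2)$\Rightarrow$(3) is obvious.

(3)$\Rightarrow$(1).
By Lemma~\ref{lem:base-change} we may replace~$\cX$ by~$\cX_n$ and assume that a model~$F \colon \Db(\cX) \to \cD$ exists over~$R$.
Extend the ground field to an arbitrary field~$\kk \supset \CC$. We claim that~$\rK_i(X_{0,\kk}) = 0$ for~$i < 0$.

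The $R$-linear endofunctors of~$\Db(\cX)$ are given by kernels in~$\Db(\cX \times_R \cX)$, see~\cite{BNP}.
They act on~$\Perf(X_0)$, and hence on its K-theory, additively in triangles.
The kernel of~$\Cone(\id \to F^!F)$ is supported on~$X_0 \times X_0$,
so it is a finite extension of shifts of sheaves on the products~$Y_v \times Y_w$.
The functor given by such a sheaf factors through the vertical category~$\Db(Y_w)$.
Its action on~$\rK_i$ thus factors through~$\rK_i(Y_w[\eps])$, which is zero by Lemma~\ref{lem:eps}.
So~$F^!F$ acts on~$\rK_i(X_{0,\kk})$ as the identity.

On the other hand, $\Coh(\cD) = \cD_0$, so the functor~$\Perf(X_0) \to \cD_0$ extends to~$\Db(X_0)$.
The negative K-groups of a noetherian abelian category vanish~\cite{Sch}, so~$F^!F$ acts by zero. This proves the claim.

By Lemma~\ref{lem:descent}, the complex~$\rK_0(X^{(\bullet)}_\kk)$ is exact in degrees~$1$ and~$2$.
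The rank splits off~$C^\bullet(\Delta)$ as a direct summand, so~$\Delta$ is acyclic.
For a line bundle~$L$ on~$X^{(1)}_\kk$ the class~$[L] - [\cO]$ is a cocycle, hence a coboundary.
Taking determinants, we see that~$\Pic(X^{(0)}_\kk) \to \Pic(X^{(1)}_\kk)$ is surjective.

For~$\kk = \CC$ this shows that~$\lambda$ is surjective.
Taking for~$\kk$ the function field of~$\Pic^0(X^{(1)})$, we obtain a rational section~$\sigma$ of~$\mathsf{d}$ over~$\Pic^0(X^{(1)})$.
Its target is a translate of an abelian variety, so~$\sigma$ is a morphism, and~$\sigma - \sigma(0)$ is a homomorphic section.
\end{proof}

\begin{remark}
\label{rem:monodromy}
By the weight spectral sequence~\cite{St}, the monodromy of~$\cX$ on rational cohomology is trivial
if and only if~$\Delta$ is acyclic over~$\QQ$ and~$\mathsf{d}$ is surjective on~$\Pic^0$.
This is weaker than being of compact type.
For example, an Enriques surface degenerates to a union~$Y \cup \P^2$,
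where a rational curve in~$|-2K_Y|$ on a rational surface~$Y$ is glued to a conic, see~\cite{Mo}.
The monodromy is trivial, but~$\lambda$ takes only even values. So no base change has a smooth categorical model.
\end{remark}

We conclude with a class of surfaces for which there is no obstruction.

\begin{corollary}
\label{cor:genus-zero}
Let~$X_K$ be a smooth projective geometrically connected surface over~$K$.
Assume that a general complex fiber~$X$ of the corresponding family has~$p_g(X) = 0$ and~$\rH_1(X,\ZZ) = 0$.
Then every semistable model of~$X_K$ is of compact type.
In particular, after a base change~$X_K$ has a smooth categorical model of the form~\eqref{eq:intro}.
\end{corollary}

\begin{proof}
A semistable model exists after a base change~\cite{KKMS}, so it is enough to prove the first assertion.
Write~$Y,D,P$ for~$X^{(0)},X^{(1)},X^{(2)}$.
The weight spectral sequence~$E_1^{a,b} \Rightarrow \rH^{a+b}(X)$ exists with coefficients in~$\QQ$ or~$\FF_\ell$, see~\cite{St,RZ}.
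Its rows for~$b = 0,1,2$ are
\begin{gather*}
\rH^0(Y) \to \rH^0(D) \to \rH^0(P),
\qquad\quad
\rH^1(Y) \to \rH^1(D),
\\
\rH^0(D) \to \rH^2(Y) \oplus \rH^0(P) \to \rH^2(D),
\end{gather*}
with~$\rH^b(Y)$ in the column~$a = 0$. The remaining rows are given by the duality between~$E_1^{a,b}$ and~$E_1^{-a,4-b}$.

Over~$\QQ$ the sequence degenerates at~$E_2$ and computes the limit mixed Hodge structure.
Since~$p_g(X) = 0$, the limit structure on~$\rH^2(X)$ is pure of type~$(1,1)$.
Hence~$\rH^2(\Delta,\QQ) = 0$, $b_1(Y) \ge b_1(D)$, and~$\rH^{2,0}(Y) = 0$.

Now take coefficients in~$\FF_\ell$ for an arbitrary prime~$\ell$, so that~$\rH^1(X) = \rH^3(X) = 0$.
The term~$E_2^{1,0} = \rH^1(\Delta,\FF_\ell)$ survives, so it vanishes.
Thus~$\rH_1(\Delta,\ZZ) = 0$. The group~$\rH_2(\Delta,\ZZ)$ is free of rank zero, so~$\Delta$ is acyclic.
Then~$E_2^{0,1}$ survives as well, and~$\rH^1(Y,\FF_\ell) \to \rH^1(D,\FF_\ell)$ is injective.
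Comparing dimensions, we see that it is bijective and that~$\rH_1(Y,\ZZ)$ is torsion free.
It follows that~$\mathsf{d}$ is an isomorphism on~$\Pic^0$ and that~$\rH^2(Y,\FF_\ell) = \NS(Y)/\ell$.

By duality~$E_2^{-1,3} = E_2^{-2,4} = 0$. So~$E_2^{1,2}$ survives to~$\rH^3(X)$ and must vanish.
This means that~$C_1(\Delta)/\ell$ is generated by the image of~$\lambda$ and by the boundaries, which form the image of~$\rH^0(P)$.
By Lemma~\ref{lem:boundaries}, $\lambda$ is surjective modulo every prime, hence surjective.
\end{proof}

\end{document}
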